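\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sf}{\mathbb S}
\newcommand{\e}{\hat\varepsilon}
\newcommand{\Lo}{\mathcal L}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\capa}{cap}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\numberwithin{equation}{section}

\begin{document}

\title[The rate of Lagrangian neck pinches]{The blow-up rate of neck pinches in Lagrangian mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exact rate at which a nondegenerate Lawlor neck pinches under the Lagrangian mean curvature flow, in every dimension and without symmetry assumptions. For surfaces the size of the neck is asymptotic to $2e^{-(1+\gamma)/2}\sqrt{T-t}\,e^{-\sqrt{|\log(T-t)|/2}}$, where $\gamma$ is Euler's constant. All other Lawlor neck pinches are faster by a power of $T-t$.
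\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a Calabi--Yau manifold of complex dimension $m\ge2$, with K\"ahler form $\omega=g(J\cdot,\cdot)$ and parallel holomorphic volume form $\Omega$. An oriented Lagrangian submanifold $L$ is \textit{graded} if $\Omega|_L=e^{i\theta}d\mu$ for a real function $\theta$, its \textit{angle}. Its mean curvature vector is $H=J\nabla\theta$, and the mean curvature flow preserves this class of submanifolds \cite{smoczyk}.

Basic stationary solutions in $\C^m$ are the \textit{Lawlor necks} \cite{lawlor}. Such a neck $N$ is an exact special Lagrangian, diffeomorphic to $\Sf^{m-1}\times\R$ and asymptotic to two transverse planes $P_1,P_2$ through the origin. For $m=2$ it is a complex curve for a rotated complex structure $I$, and we fix its size by writing
\begin{equation}\label{eq neck}
N=\{\zeta e_1+\zeta^{-1}e_2:\zeta\in\C\setminus\{0\}\},
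\end{equation}
where $e_i\in P_i$ are unit vectors and scalars act through $I$. The angle between the complex lines $P_1,P_2$ is denoted by $\varphi\in(0,\pi/2]$. For $m\ge3$ we put $\capa(N)=\int_N|\nabla u|^2$, where $u$ is the harmonic function with limits $0$ and $1$ on the two ends.

In Joyce's programme \cite[Conjecture 3.16]{joyce} the flow decomposes a Lagrangian by pinching off such necks.

\begin{definition}\label{def pinch}
Let $L_t$, $t<T$, be a smooth graded Lagrangian mean curvature flow, properly immersed near $x_0\in X$. Use normal coordinates at $x_0$. We call $(x_0,T)$ a {\sl Lawlor neck pinch} if there are a Lawlor neck $N$, points $q(t)$ and sizes $\varepsilon(t)>0$ such that $|q|+\varepsilon=o(\sqrt{T-t})$ and the following holds. Whenever $t_j\to T$, $\rho_j\to0$ and $\varepsilon(t_j)/\rho_j\to l<\infty$, then
$$\rho_j^{-1}\big(L_{t_j}-q(t_j)\big)\to lN$$
locally in $C^1$ with multiplicity one. For $l=0$ this means convergence to $P_1\cup P_2$ away from the origin.
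\end{definition}

For rational graded flows in a compact Calabi--Yau surface, Lotay, Schulze and Sz\'ekelyhidi \cite[Theorem 1.1 and Section 8]{lss} proved that a singularity is of this kind as soon as one tangent flow is a transverse pair of multiplicity one planes. For higher dimensions see \cite{wood,ls,blow}. Let
$$Q_\rho=\{(x,t):x\in L_t,\ |x|\le\rho,\ T-\rho^2\le t<T\},\qquad\delta(\rho)=\osc_{Q_\rho}\theta.$$
We call the pinch \textit{degenerate} if $\delta(\rho)=O(\rho^\alpha)$ for every $\alpha<1$, and \textit{nondegenerate} otherwise. The second class contains the nondegenerate neck pinches of Sz\'ekelyhidi \cite{sz}, for which the normalized angle tends to two different constants on the two planes. He showed that in dimension two these singularities occur, that they are stable, and that any neck pinch can be perturbed into one of them.

How fast do these generic singularities form? By Neves \cite{neves} they are of type-II. To our knowledge their rate has remained open, even under symmetry assumptions. We prove that it is universal. Below $f\sim h$ means $f/h\to1$ as $t\to T$, and $Y$ is the position vector of $N$.

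\begin{thma}
Let $(x_0,T)$ be a Lawlor neck pinch and $\tau=|\log(T-t)|$.
\begin{enumerate}[\rm(a)]
\item If it is degenerate, then $\varepsilon(t)=O\big((T-t)^{3/4-\eta}\big)$ for every $\eta>0$.
\item If it is nondegenerate and $m=2$, then, with Euler's constant $\gamma$,
$$\varepsilon(t)\sim2e^{-(1+\gamma)/2}\sqrt{T-t}\;e^{-\sqrt{\tau/2}}.$$
\item If it is nondegenerate and $m\ge3$, then
$$\varepsilon(t)\sim\sqrt{T-t}\,\left(\frac{(4\pi)^{m/2}}{(m-2)\capa(N)\,\tau}\right)^{\frac1{m-2}}.$$
\item In the cases {\rm(b)} and {\rm(c)}, on a small fixed ball around $x_0$,
$$\sup|A|\sim\frac{\max_N|A|}{\varepsilon(t)},\qquad\sup|H|\sim\frac{\varepsilon(t)}{2(T-t)}\max_N|Y^\perp|.$$
\end{enumerate}
\end{thma}

For \eqref{eq neck} the two maxima equal $\cos(\varphi/2)/\sin^2(\varphi/2)$ and $2\cos(\varphi/2)$. Part (b) applies to all the compact flows with nondegenerate neck pinches constructed in \cite{sz}. The next result shows that the nondegenerate case occurs in every dimension. Recall that \textit{almost calibrated} means $\osc\theta<\pi$.

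\begin{thmb}
Let $L_t\subset\C^m$ be an almost calibrated $\mathbb O(m)$-equivariant flow with nowhere vanishing $H$, whose profile curve is a properly embedded line avoiding the origin. Suppose that its parabolic rescalings at $(0,T)$ converge with multiplicity one to a pair of transverse planes with the same angle. Then $(0,T)$ is a nondegenerate Lawlor neck pinch.
\end{thmb}

An example is the flow of the curve $\sin(\pi s/\vartheta)^{-\vartheta/\pi}e^{is}$, $0<s<\vartheta$, where $\pi/m<\vartheta<2\pi/m$. Its angle $\pi+(m-\pi/\vartheta)s$ has positive derivative, and the maximum principle preserves this. The singularity and its tangent flow are provided by Neves \cite{neves} and Wood \cite{wood}.

Our argument has a parallel in the work of Savas-Halilaj and Smoczyk \cite{ss} on Whitney spheres. They couple the area of a loop of the profile curve with its opening angle: the angle determines the derivative of the area, and the derivative of the angle is a boundary term at the origin. A similar pair of quantities appears at a neck. Without symmetry, the area becomes the jump of a primitive of the Liouville form across the neck, the opening angle becomes the jump of $\theta$, and the boundary term becomes the flux of $\theta$ through the neck. Their lower bound for $|H|/|x|$ is the main input for Theorem B. The caloric function $b$ of Section 3 is due to Neves \cite{neves}, and the linearization of the angle on a pair of planes is taken from \cite{lss,sz}.

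Recently Stolarski and Su \cite{stsu,stsu2} constructed non-compact symmetric flows in dimensions $m\ge3$ with precisely described singularities, some with bounded mean curvature. Su, Tsai and Wood \cite{stw} constructed necks that pinch at a precise rate in infinite time. These papers produce particular solutions, whereas Theorem A concerns every Lawlor neck pinch. Lotay and Oliveira \cite{lo} proved that $H$ blows up at nondegenerate neck pinches, and part (d) gives the exact asymptotics. Up to the constant, the law in (b) is that of the stable collapse in the Keller--Segel system \cite{hv,cgmn}. We do not classify the degenerate rates, and we do not claim that the exponent $3/4$ is optimal.

\section{Lagrangian neck pinches}
\subsection{Basic facts}
In normal coordinates $g$, $\omega$ and $\Omega$ are euclidean up to $O(|x|^2)$, and the Christoffel symbols are $O(|x|)$. We arrange that $N$ has angle zero and write
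$$R=\sqrt{T-t},\qquad y=x-q(t),\qquad r=|y|,\qquad\hat r=r+\varepsilon(t).$$
Constants $C$ do not depend on time. Along the flow $\partial_t\theta=\Delta\theta$.

Let $\beta_N$ be a primitive of $\langle JY,\cdot\rangle$ on $N$. It is harmonic and $\nabla\beta_N=JY^\perp$. If $m\ge3$, then $|Y^\perp|=O(|Y|^{1-m})$, so $\beta_N$ has limits on the two ends. They differ by the maximum principle. We label the planes so that the limit on $P_1$ exceeds that on $P_2$ by $a>0$. The flux of $\beta_N$ through the neck towards $P_1$ is then $a\capa(N)$.

If $m=2$, then $\omega$ is the real part of an $I$-holomorphic volume form $\varpi$ with $|\varpi(e_1,e_2)|=\sin\varphi$. On $N$ we have $\varpi(Y,\cdot)=-2\varpi(e_1,e_2)\,d\zeta/\zeta$. Since $N$ is exact, we may label the planes so that
\begin{equation}\label{eq betaN}
\beta_N=2\sin\varphi\,\log|\zeta|.
\end{equation}
In all dimensions a nonzero linear function grows linearly on $N$, because $P_1+P_2=\C^m$.

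\begin{lemma}\label{lem tube}
Let $\rho$ be small and $(\partial_t-\Delta)u\le0$ for $|x|\le\rho$, $t\ge t_0$. If $u\le0$ on $|x|=\rho$ and $u\le U$ at $t_0$, where $U\ge0$, then $u\le2Ue^{-(t-t_0)/\rho^2}$.
\end{lemma}
\begin{proof}
Since $(\partial_t-\Delta)|x|^2=-2m+O(|x|^2)$, the function $e^{-(t-t_0)/\rho^2}(2-|x|^2/\rho^2)$ is a supersolution.
\end{proof}

\subsection{Static limits}
Applying Definition \ref{def pinch} on dyadic annuli, we find a small $R_0$ and a large $K_0$ with the following properties for $t\ge T-R_0^2$. The set $L_t\cap B_{R_0}$ is a cylinder over $\Sf^{m-1}$ with bounded area ratios. Any two of its points with $\hat r\le\rho$ are joined by a path of length at most $C\rho$. Its part $\{r\ge K_0\varepsilon\}$ consists of two \textit{ends} $E_1,E_2$, which are close to $q+P_1$ and $q+P_2$ at every scale. Moreover $e^{i\theta}\to1$ as $(x,t)\to(0,T)$, so by connectedness we may assume $\theta\to0$.

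\begin{lemma}\label{lem static}
For sequences as in Definition \ref{def pinch}, the flows $\rho_j^{-1}(L_{t_j+\rho_j^2s}-q(t_j))$ converge locally smoothly to the static flow $lN$, away from the origin if $l=0$. The convergence is uniform up to the singular time. After decreasing $R_0$ we have on $Q_{R_0}$
\begin{equation}\label{eq basic}
\hat r^{k}|\nabla^{k-1}A|\le C_k,\qquad\hat r^k|\nabla^k\theta|\le C_k\,\delta\big(2(r+R)\big),\qquad k\ge1.
\end{equation}
\end{lemma}
\begin{proof}
For an ambient cut-off function $\phi$ we have
$$\frac d{dt}\int\theta^2\phi^2d\mu\le-\int|H|^2\phi^2d\mu+5\int\theta^2|D\phi|^2d\mu.$$
As $\theta\to0$, the integral of $|H|^2$ over bounded space-time regions of the rescaled flows tends to zero. Since $\frac d{dt}\int\phi\,d\mu=\int(\langle D\phi,H\rangle-\phi|H|^2)d\mu$, the area measures converge to that of $lN$, uniformly for bounded $s$. White's theorem \cite{white} states that Gaussian density ratios close to one imply local curvature bounds, and it gives the smooth convergence. Taking $\rho_j=\hat r$ at any given sequence of points, we obtain scale invariant bounds in backward parabolic balls of radius comparable to $\hat r$. Interior estimates for the heat equation give the bounds on $\theta$.
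\end{proof}
In particular the flow extends smoothly to $t=T$ away from the origin.

\section{Evolution equations}
\subsection{The angle}
Fix $\alpha\in(0,1)$ and put
$$d(\rho)=\sup_{K\ge1}K^{-\alpha}\delta(\min\{K\rho,R_0\}),\qquad d_t(\rho)=d(\max\{\rho,R\}).$$
For $\rho\le R_0$ the function $d$ is non-decreasing, $\delta\le d$, and $d(K\rho)\le K^\alpha d(\rho)$ for $K\ge1$. Since the flow is not static, $d(\rho)\ge\rho^\alpha/C$.

\begin{lemma}\label{lem angle}
\begin{enumerate}[\rm(a)]
\item For sequences as in Definition \ref{def pinch} with $l=0$ there are constants $c_j$ such that, on the rescaled flows, $(\theta-c_j)/d_{t_j}(\rho_j)$ subconverges smoothly to constants $\kappa_i$ on $P_i\setminus\{0\}$.
\item If in addition $\rho_j=\sqrt{T-t_j}$, then along this subsequence $\delta(K\rho_j)/d(\rho_j)\to|\kappa_1-\kappa_2|$ for every $K>0$.
\item If $\rho^{-\alpha}\delta(\rho)$ is unbounded, then $d\le C\delta$ and $\delta(\rho/2)/\delta(\rho)\to1$ as $\rho\to0$. In particular $\delta$ decays more slowly than any power of $\rho$.
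\end{enumerate}
\end{lemma}
\begin{proof}
(a) On parabolic balls of radius $K\ge1$ the normalized angle has oscillation at most $CK^\alpha$. A subsequence therefore converges to ancient solutions of the heat equation on the punctured planes. They are locally bounded, so they extend across the origin. They grow sublinearly, so they are constant.

(b) The convergence is uniform on $\{\sigma\le|x|\le K\}$ for bounded times, up to the singular time. Apply Lemma \ref{lem tube} on $\{|x|\le\sigma\}$, starting one unit of time before the parabolic ball of radius $K$ begins. There the normalized angle lies between $\kappa_1$ and $\kappa_2$ up to $Ce^{-1/\sigma^2}+o(1)$. Now let $\sigma\to0$.

(c) By (b) we have $\delta(\rho)-\delta(\rho/2)=o(d(\rho))$. Call $\rho=2^{-k}R_0$ a record if $\rho^{-\alpha}\delta(\rho)$ is at least as large as at all larger radii of this form. There are arbitrarily small records, and at a record $d(\rho)\le2^\alpha\delta(\rho)$. Hence at a small record $\delta(\rho/2)\ge(1-o(1))\delta(\rho)\ge2^{-\alpha}\delta(\rho)$, and $\rho/2$ is a record as well. So all small dyadic radii are records, and the claims follow.
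\end{proof}

\subsection{Flatness of the ends}
Fix $\alpha_1\in(\alpha,1)$. The next lemma shows that the angle controls the shape of the ends.

\begin{lemma}\label{lem flat}
For every $\eta>0$ there is $C_\eta$ such that, for $t$ close to $T$, on both ends
$$r|A|+\frac{|y^\perp|}r\le C_\eta\big((\varepsilon/r)^{\alpha_1}+r^{\alpha_1}\big)+\eta\,d_t(r).$$
\end{lemma}
\begin{proof}
Suppose that the bound for $r|A|$ fails with $C_\eta=j$ at times $t_j\to T$. Choose a point of the ends where the quotient of $r|A|$ by the right hand side is maximal. Let $\rho_j$ and $n_j$ be the values of $r$ and $r|A|$ there. As $r|A|$ is bounded, $\rho_j\to0$ and $\varepsilon(t_j)/\rho_j\to0$. Moreover $n_j\ge\eta\,d_{t_j}(\rho_j)$ and
$$r|A|\le n_j\max\{r/\rho_j,\rho_j/r\}^{\alpha_1}.$$
Rescale by $\rho_j^{-1}$ and write the end containing the point as the graph of $w_j$ over larger and larger annuli in $P_i$. Subtract from $w_j$ its affine approximation at a fixed point and divide by $n_j$. The resulting functions $v_j$ solve linear equations $g_j^{kl}\partial_k\partial_lv_j=f_j$ whose coefficients tend to the identity.

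The contribution of $H$ to $f_j$ tends smoothly to zero by Lemma \ref{lem angle}(a). So does that of the Christoffel symbols, because $\rho_j(\rho_j+R)=o(d_{t_j}(\rho_j))$. By Schauder estimates $v_j$ subconverges in $C^2$ to a harmonic function $v$ on $P_i\setminus\{0\}$ which is not affine and satisfies $|Dv|\le C(|Y|^{\alpha_1}+|Y|^{-\alpha_1})$. But such a function is bounded near the origin, extends across it, and is affine by Liouville's theorem. This is a contradiction.

The derivative of $y^\perp$ along $L_t$ is at most $Cr(|A|+|x|)$. Integrating along gradient lines of $r$ from $r=K_0\varepsilon$ gives the bound for $y^\perp$.
\end{proof}

\subsection{The symplectic area}
Choose a one-form $\lambda=\langle Jx,\cdot\rangle+O(|x|^3)$ with $d\lambda=2\omega$. If $F_t$ parametrizes the flow, then $\partial_tF_t^*\lambda=d(\lambda(H)-2\theta)$. So for $m=2$ the period of $\lambda$ around the neck is constant in time. It vanishes because the neck shrinks. For $m\ge3$ there are no periods. Hence there is a function $\beta$ on $Q_{R_0}$ with
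\begin{equation}\label{eq beta}
d\beta=\lambda|_{L_t},\qquad\partial_t\beta=\lambda(H)-2\theta,\qquad\Delta\beta=\lambda(H)+O(|x|^2).
\end{equation}
The last identity holds since the covariant derivative of $\lambda$ is $\omega+O(|x|^2)$. On an equivariant Lagrangian, $\beta$ is twice the area swept out by the position vector of the profile curve. The function
$$b:=\beta-2(T-t)\theta\qquad\text{satisfies}\qquad(\partial_t-\Delta)b=O(|x|^2).$$

\begin{lemma}\label{lem b}
After adding a constant to $\beta$, we have $\sup_{Q_\rho}|b|=o(\rho^2d(\rho))$.
\end{lemma}
\begin{proof}
Letting $t\to T$ in Lemma \ref{lem flat}, we get $|\nabla\beta|\le|x^\perp|+C|x|^3=o(|x|d(|x|))$ on $L_T$. So on each end of $L_T$ the function $b=\beta$ is a constant plus $o(|x|^2d(|x|))$. For $t$ close to $T$, points of the two ends with $|x|=\sigma$ are joined in $L_t$ by a path of length $C\sigma$. Therefore the two constants agree, and we take them to be zero.

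Now $\partial_tb=\lambda(H)-2(T-t)\Delta\theta$. By Lemma \ref{lem angle}(a) this is $o(d(\rho))$ for $\rho/2\le|x|\le2\rho$ and $t\ge T-16\rho^2$, and there the points move by $o(\rho)$ in total. Integrating backwards from $T$ gives $b=o(\rho^2d(\rho))$ on $|x|=\rho$ for these times. By Lemma \ref{lem tube}, in which the forcing term contributes $O(\rho^4)$,
$$\sup_{Q_\rho}|b|\le o(\rho^2d(\rho))+2e^{-15}\sup_{Q_{4\rho}}|b|.$$
Thus $B(\rho)=\sup_{Q_\rho}|b|/(\rho^2d(\rho))$ satisfies $B(\rho)\le o(1)+B(4\rho)/2$, and $B(\rho)\to0$.
\end{proof}

On the scale of the neck, that is locally in $C^1$ in the variable $Y=y/\varepsilon$,
\begin{equation}\label{eq expansion}
\beta=\text{const}+\varepsilon\lambda_q(Y)+\varepsilon^2\big(\beta_N+o(1)\big).
\end{equation}
Here $\lambda_q$ is the value of $\lambda$ at $q$, so $|\lambda_q|\sim|q|$. On $N$, modulo constants, $\beta_N$ and the coordinate functions are linearly independent. By Lemma \ref{lem b} the oscillation of $\beta$ on the neck is at most $3R^2d(R)$. Consequently
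\begin{equation}\label{eq size}
\varepsilon^2+\varepsilon|q|\le CR^2d(R).
\end{equation}

\section{Rescaling the neck}
In the three subsections below the pinch is nondegenerate, and $\alpha$ is chosen so that Lemma \ref{lem angle}(c) applies. We pass to $M_\tau=R^{-1}L_t$, where $R=e^{-\tau/2}$. We keep the symbols $x,q,y,r,\hat r,A,H$ for the rescaled quantities, divide $\beta$ and $b$ by $R^2$, and write
$$\e=\varepsilon/R,\qquad\ell=-\log\e,\qquad\delta=\delta(R).$$
Then $\e+|q|\to0$, and $\delta\ge e^{-\eta\tau}$ for any $\eta>0$ and large $\tau$. The ambient metric is now euclidean up to $O(e^{-\tau}|x|^2)$, and these errors are absorbed in the error terms below.

Let $c=c(\tau)$ be a value of $\theta$ on the neck. The previous sections give
\begin{align}
|\theta-c|+\hat r|H|+\hat r^2|\nabla^2\theta|&\le C\delta(1+r),\label{eq r1}\\
r|A|+|y^\perp|/r&\le C(\e/r)^{\alpha_1}+C\delta(1+r)\quad\text{on }E_i,\label{eq r2}\\
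b=\beta-2\theta&=o(\delta)\quad\text{on bounded sets}.\label{eq r3}
\end{align}
Along subsequences $(\theta-c)/\delta$ tends to constants $\kappa_i$ on $P_i\setminus\{0\}$, with $|\kappa_1-\kappa_2|=1$.

For $m=2$ we will use Green's formula on the ends. Let $\partial_n$ denote the conormal derivative in the direction of increasing $r$, and put
$$F_i(u,s)=\oint_{E_i\cap\{r=s\}}\partial_nu,\qquad[u]_{i,s}=\oint_{E_i\cap\{r=s\}}u\,\partial_n\log r.$$
We call $F(u)=F_1(u,K_0\e)$ the \textit{flux} of $u$. For $K_0\e\le s_0<s_1\le1$,
\begin{equation}\label{eq green}
[u]_{i,s_1}-[u]_{i,s_0}=\int_{s_0}^{s_1}F_i(u,s)\frac{ds}s+\int_{E_i\cap\{s_0<r<s_1\}}u\,\Delta\log r\,d\mu.
\end{equation}
In euclidean space $\Delta\log r=2|y^\perp|^2/r^4+\langle H,y\rangle/r^2$. Hence, for $r\le1$,
\begin{equation}\label{eq log}
|\Delta\log r|\le Cr^{-2}\big((\e/r)^{\alpha_1}+\delta\big).
\end{equation}
In a sign $\pm$ or $\mp$, the upper choice refers to $E_1$ and the lower to $E_2$.

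\subsection{The angle determines the size}
\begin{lemma}\label{lem size}
We have $\kappa_1-\kappa_2=1$. If $m\ge3$, then $\delta\sim a\e^2/2$ and $q=o(\e)$. If $m=2$, then $\delta\sim2\sin\varphi\;\e^2\ell$ and $|q|\le C\e\ell$.
\end{lemma}
\begin{proof}
We argue along subsequences. By \eqref{eq r3} the function $u=(\beta-2c)/\delta$ is bounded for $r\le1$ and tends to $2\kappa_i$ on $P_i\setminus\{0\}$. By \eqref{eq expansion} and \eqref{eq size} it converges on the scale of the neck to $p\beta_N+\xi+\text{const}$, where $p=\lim\e^2/\delta$ and $\xi$ is linear with $|\xi|=\lim\e|q|/\delta$. This limit is bounded on $N$. Hence $\xi=0$, and also $p=0$ if $m=2$. For fixed small $\sigma$ and large $\tau$, \eqref{eq beta} and \eqref{eq r1} give
\begin{equation}\label{eq lapu}
|\Delta u|\le C\sigma/\hat r\qquad\text{for }r\le\sigma.
\end{equation}

{\bf Case 1: $m\ge3$.} Since $r|H|\to0$, we have $\Delta r^{-1/2}\le0$ and $\Delta r\ge1/r$ on $E_i\cap\{r\le\sigma\}$. The maximum principle yields there
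$$|u-2\kappa_i|\le C(\e/r)^{1/2}+C\sigma(\sigma-r)+o(1).$$
As $\sigma$ is arbitrary, the limit on $N$ tends to $2\kappa_i$ on the $i$-th end. So $pa=2(\kappa_1-\kappa_2)$, and $p\ge0$ forces $pa=2$. Now $\xi=0$ gives $q=o(\e)$.

{\bf Case 2: $m=2$.} The oriented special Lagrangian planes of angle $c$ are the complex lines of one constant complex structure. So along the circle $E_1\cap\{r=K_0\e\}$ the conormal is a fixed linear image of the unit tangent, up to $O(\delta)$. Its integral is therefore $O(\delta\e)$. Thus \eqref{eq expansion} and \eqref{eq betaN} give
\begin{equation}\label{eq fluxu}
F(u)=(4\pi\sin\varphi+o(1))\,\e^2/\delta+O(\e).
\end{equation}
Fix $K\ge K_0$ and let $s_0=K\max\{\e,\delta^2\}$. On $\{r\le s_0\}$ the function $u$ is a constant $u_0$ plus $o(1)$. This follows from $p=\xi=0$ if $\e\ge\delta^2$, and from $|\nabla u|\le1/\delta$ otherwise. By \eqref{eq lapu}, $F_i(u,s)=\pm F(u)+O(\sigma s)$. Apply \eqref{eq green} to $u-u_0$ between $s_0$ and $\sigma$, use \eqref{eq log}, and subtract the results for the two ends:
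$$4\pi(\kappa_1-\kappa_2)=2F(u)\log(\sigma/s_0)+O(\sigma^2+K^{-\alpha_1})+o(1).$$
Since $\sigma$ and $K$ are arbitrary,
$$F(u)\,\big|\log\max\{\e,\delta^2\}\big|\to2\pi(\kappa_1-\kappa_2).$$
By \eqref{eq fluxu} this is impossible if $\e\le\delta^2$. Therefore $2\sin\varphi\,\e^2\ell/\delta\to\kappa_1-\kappa_2$, and this number must be $1$. The bound on $q$ follows from \eqref{eq size}.
\end{proof}

\subsection{The long neck in dimension two}
For $m=2$ the angle changes gradually over all scales between $\e$ and $1$. We first show that it is almost harmonic at each fixed time.

\begin{lemma}\label{lem lap}
If $m=2$, then $|\Delta\theta|+|\Delta b|\le C\delta\ell^4$ for $r\le1$.
\end{lemma}
\begin{proof}
By \eqref{eq beta} and Lemma \ref{lem size}, $|\Delta\beta|\le C\delta\ell$. By \eqref{eq r1}, $|\Delta\theta|\le C\delta\ell^2$ for $|x|\ge1/\ell$. It remains to estimate $\Delta\theta$ for $|x|\le1/\ell$.

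Consider the flow $R^{-1}L_{T+R^2s}$, $-2\le s\le-1$, with $R$ fixed. By Lemmas \ref{lem angle}(c) and \ref{lem size}, its neck has size comparable to $\e$ and lies within $C\sigma$ of the origin, where $\sigma=\e\ell$. The induced metric has time derivative $-2\langle H,A\rangle$, so \eqref{eq basic} implies
$$|(\partial_s-\Delta)\Delta\theta|\le\frac{C\delta^2}{\hat r^4}\le\frac{C\delta^2\ell^4}{(|x|^2+\sigma^2)^2}.$$
For $|x|\le1/\ell$ the function $G=-\log(|x|^2+\sigma^2)$ satisfies $0\le G\le C\ell$ and
$$(\partial_s-\Delta)G\ge\frac{4\sigma^2-Ce^{-\tau}}{(|x|^2+\sigma^2)^2}\ge\frac{\sigma^2}{(|x|^2+\sigma^2)^2}.$$
At $s=-2$ we have $|\Delta\theta|\le C\delta/\e^2\le C\ell$. Apply Lemma \ref{lem tube} with radius $1/\ell$ to $\Delta\theta$ and to $-\Delta\theta$, after subtracting $C\delta^2\ell^4\sigma^{-2}G+C\delta\ell^2$. At $s=-1$ we obtain
$$|\Delta\theta|\le C\delta^2\ell^5\sigma^{-2}+C\delta\ell^2+C\ell e^{-\ell^2}\le C\delta\ell^4.\qedhere$$
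\end{proof}

\begin{lemma}\label{lem resist}
Let $m=2$, let $u$ be $\theta$ or $b$, and put $F=F(u)$ and $n=|F|+\delta^{9/8}$. Let $\rho\sim\delta^{1/3}$, and let $u_0$ be the value of $u$ at a point corresponding to $\zeta=1$. Then
\begin{enumerate}[\rm(a)]
\item $\hat r|\nabla u|\le Cn$ for $r\le4\rho$,
\item $u-u_0=\frac F{2\pi}\log|\zeta|+o(n)$ in $C^1$ on the scale of the neck,
\item $[u-u_0]_{i,\rho}=\pm F\log(\rho/\e)+o(n)$,
\item $n=O(\delta/\ell)$ for $u=\theta$, and $n=o(\delta/\ell)$ for $u=b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both $N$ and a punctured plane are conformal to $\C\setminus\{0\}$. By Fourier expansion, a harmonic function on either of them with $|Y||\nabla v|\le C(1+|Y|^{1/2})$ is a constant plus a multiple of $\log|\zeta|$.

(a) We claim that the quotient of $\hat r|\nabla u|$ by $|F|+\delta\ell^4\hat r^{1/2}$ is bounded for $r\le1/2$. Otherwise its maxima tend to infinity along a sequence of times. Interior estimates give $\hat r|\nabla u|\le C\delta\ell^4$, so $\hat r\to0$ at the maximum points. Rescale by $\hat r^{-1}$ and divide $u$ by $\hat r|\nabla u|$, both evaluated at these points. By Lemma \ref{lem lap} we obtain, modulo constants, a nonconstant harmonic limit on a dilate of $N$ or on a punctured plane. It has the growth above and zero flux, which is impossible. Now (a) follows from $\delta\ell^4\rho^{1/2}=o(\delta^{9/8})$.

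(b) By (a), every limit of $(u-u_0)/n$ on $N$ is a multiple of $\log|\zeta|$. The flux determines the factor.

(c) Apply \eqref{eq green} to $u-u_0$ between $K\e$ and $\rho$. We have $F_i(u,s)=\pm F+O(\delta\ell^4s^2)$. By (b),
$$[u-u_0]_{i,K\e}=\pm F\log K+O(nK^{-1})+o(n).$$
By (a), $|u-u_0|\le Cn\log(r/\e)$. So by \eqref{eq log} the last term in \eqref{eq green} is at most $Cn(K^{-\alpha_1}\log K+\delta\ell^2)$. Let $\tau\to\infty$ and then $K\to\infty$.

(d) This follows from (c), since $\log(\rho/\e)\sim\ell/3$ and the oscillation of $u$ is $O(\delta)$, respectively $o(\delta)$.
\end{proof}

\subsection{The flux of the angle}
\begin{lemma}\label{lem H}
For all $m\ge2$ the functions $\theta/\e^2$ converge modulo constants to $\beta_N/2$, in $C^1$ on the scale of the neck. Moreover $\sup|H|\sim\frac12\e\max_N|Y^\perp|$.
\end{lemma}
\begin{proof}
For $m\ge3$ the first claim follows from \eqref{eq expansion}, \eqref{eq r1}, \eqref{eq r3} and Lemma \ref{lem size}. For $m=2$, Lemma \ref{lem resist} shows that, modulo constants, $b/\e^2\to0$ and $\theta/\e^2$ subconverges to a multiple of $\log|\zeta|$. So the linear term in \eqref{eq expansion} disappears in the limit, and the first claim follows again.

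If $m\ge3$ and $r\le1$, or if $m=2$ and $r\le\delta^{1/3}$, we have $|H|\le C\e^2/\hat r$. Elsewhere $|H|=o(\e)$ by \eqref{eq r1}. Hence the supremum of $|H|$ is determined on the scale of the neck.
\end{proof}

We parametrize $M_\tau$ so that it moves with the normal velocity $V=H+x^\perp/2$. Let $\Lo=\Delta-\frac12\langle x,\nabla\cdot\rangle$. Let $d\nu$ be $(4\pi)^{-m/2}e^{-|x|^2/4}d\mu$, cut off smoothly between $|x|=\tau$ and $|x|=2\tau$. We have $\partial_\tau\theta=\Lo\theta$, and as in Huisken's monotonicity formula \cite{huisken}
\begin{equation}\label{eq huisken}
\frac d{d\tau}\int f\,d\nu=\int(\partial_\tau f-f|V|^2)\,d\nu+O(e^{-\tau})
\end{equation}
for the functions $f$ used below. The cut-off causes errors $O(e^{-\tau})$ when we integrate $\Lo$ by parts.

By Lemma \ref{lem angle}(c) and mollification there is a smooth function $\rho(\tau)$ with $|\rho'|\le\rho$, such that $\rho\sim\delta^{1/3}$ if $m=2$ and $\rho\sim2K_0\e$ if $m\ge3$. Let $\chi$ be smooth, zero on $[0,1]$ and one on $[2,\infty)$. Put $\chi_i=\chi(|x|/\rho)$ on $E_i$ and $\chi_i=0$ elsewhere. Define
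$$\nu_i=\int\chi_i\,d\nu,\qquad\theta_i=\frac1{\nu_i}\int\theta\chi_i\,d\nu,\qquad D=\theta_1-\theta_2.$$
The function $D$ takes the place of the opening angle in \cite{ss}. By dominated convergence and Lemma \ref{lem size}, $\nu_i\to1$ and $D\sim\delta$. From \eqref{eq huisken},
\begin{equation}\label{eq mean}
\nu_i\theta_i'=\int\chi_i\Lo\theta\,d\nu+\int(\theta-\theta_i)(\partial_\tau\chi_i-\chi_i|V|^2)\,d\nu+O(e^{-\tau}).
\end{equation}

\medskip
\noindent{\bf Proof of Theorem A.}
In the degenerate case $d(R)\le CR^\alpha$ for every $\alpha<1$, so (a) follows from \eqref{eq size}. Part (d) follows from Lemmas \ref{lem static} and \ref{lem H}.

\smallskip
{\bf Part (c).} Put $\Lambda=(4\pi)^{-m/2}\capa(N)$. By Lemmas \ref{lem size} and \ref{lem H}, the first integral in \eqref{eq mean} is
$$-\int\langle\nabla\chi_i,\nabla\theta\rangle d\nu+O(e^{-\tau})=\mp(\Lambda+o(1))\,\delta\e^{m-2}.$$
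Where $\chi_i$ is not locally constant, $|V|\le C\e$ and hence $|\partial_\tau\chi_i|\le C$. So this derivative contributes $O(\delta\e^m)$.

For the remaining term let $\bar\theta$ be the $\nu$-mean of $\theta$ and $S=\int(\theta-\bar\theta)^2d\nu\sim D^2/2$. By \eqref{eq huisken}, $\int|V|^2d\nu$ is integrable in $\tau$, and
$$\int(\theta-\bar\theta)^2|V|^2d\nu\le-S'+Ce^{-\tau}.$$
For any $\eta>0$ we have $|\theta-\theta_i|\le\eta(\theta-\bar\theta)^2/\delta+C_\eta\delta$. Therefore
$$\frac1D\int|\theta-\theta_i||V|^2d\nu\le-C\eta\frac{S'}S+C_\eta\int|V|^2d\nu+Ce^{-\tau/2}.$$
Put $E=\sqrt{2D/a}\sim\e$. Divide \eqref{eq mean} by $D$ and integrate over an interval $[\tau_1,\tau_2]$ on which $E$ stays within a factor $2$ of $E(\tau_1)$. Since $\eta$ is arbitrary, we obtain, as $\tau_1\to\infty$,
$$\log\frac{E(\tau_1)}{E(\tau_2)}=(\Lambda+o(1))\int_{\tau_1}^{\tau_2}E^{m-2}d\tau+o(1).$$
Fix $k\in(1,2)$ and let $\tau_2>\tau_1$ be the first time with $E=E(\tau_1)/k$. By the last formula, $E\le(1+o(1))E(\tau_1)$ until then. The same formula shows that $E^{2-m}$ increases on this interval by
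$$(m-2)\Lambda(\tau_2-\tau_1)\big(1+O(k-1)+o(1)\big).$$
Summing over consecutive intervals and letting $k\to1$, we get $\e^{2-m}\sim(m-2)\Lambda\tau$. This is (c).

\smallskip
{\bf Part (b).} Call a term \textit{negligible} if it is $O(\delta^{1+\eta})$ for some $\eta>0$, and write $\approx$ for equality up to such terms. Let $F=F(\theta)$, and let $\theta_0$ be the constant of Lemma \ref{lem resist}. By Lemmas \ref{lem size} and \ref{lem H}, $F\sim\pi\delta/\ell$.

On the support of $\chi_i$ we have $|V|\le|H|+|y^\perp|+|q|\le C\delta^\eta(1+r)^2$ for some $\eta>0$. The function $\partial_\tau\chi_i$ is $O(1/\rho)$ and is supported on a set of area $O(\rho^2)$. So the second integral in \eqref{eq mean} is negligible. By Lemma \ref{lem lap} we may replace $\chi_i$ in the first integral by the characteristic function of $E_i'=E_i\cap\{r\ge\rho\}$. The divergence theorem gives $\nu_i\theta_i'\approx\mp F/4\pi$.

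On a plane $\Lo\log|x|=-1/2$, and the Gaussian mean of $\log|x|$ is
$$c_0=\log2-\gamma/2.$$
Put $f=\log r-c_0$. By \eqref{eq r1}, \eqref{eq r2}, \eqref{eq log} and $|q|\le C\e\ell$,
\begin{equation}\label{eq Lf}
\int_{E_i'}(1+r)\,\big|\Lo f+\tfrac12\big|\,d\nu=O(\delta^\eta).
\end{equation}
By \eqref{eq r2}, after scaling by $\rho^{-1}$ the curve $\partial E_i'$ is $O(\delta^\eta)$-close in $C^1$ to a great circle, and $[1]_{i,\rho}=2\pi+O(\delta^\eta)$. Integrating $\Lo f$ over $E_i'$ now shows $\nu_i=1+O(\delta^\eta)$. Hence
\begin{equation}\label{eq D}
\theta_i'\approx\mp\frac F{4\pi},\qquad D'\approx-\frac F{2\pi},\qquad-\frac{D'}D\sim\frac1{2\ell}.
\end{equation}

To find the constant in (b) we need the next order in $1/\ell$. Consider
$$W_i=\int(\theta-\theta_i)(\log|x|-c_0)\chi_i\,d\nu,\qquad W=W_1-W_2.$$
By dominated convergence $W=o(\delta)$. We differentiate $W_i$ using \eqref{eq huisken}. The terms containing $V$ or $\partial_\tau\chi_i$ are negligible as before. The term containing $\theta_i'$ is $o(\delta/\ell)$, because $\int(\log|x|-c_0)\chi_i\,d\nu\to0$. By Lemma \ref{lem lap} and $\big|\log|x|-\log r\big|\le C|q|/r$, we are left with
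$$W_i'=\int_{E_i'}f\,\Lo\theta\,d\nu+o(\delta/\ell).$$
Green's formula, \eqref{eq Lf} and Lemma \ref{lem resist} give
\begin{align*}
\int_{E_i'}f\,\Lo\theta\,d\nu
&\approx\int_{E_i'}(\theta-\theta_0)\Lo f\,d\nu+\frac1{4\pi}\Big([\theta-\theta_0]_{i,\rho}\mp F(\log\rho-c_0)\Big)\\
&=-\frac12(\theta_i-\theta_0)\pm\frac F{4\pi}(\ell+c_0)+o(\delta/\ell).
\end{align*}
Subtracting and using \eqref{eq D}, we find $W'=-D/2-(\ell+c_0)D'+o(\delta/\ell)$. As $WD'/D^2=o(1/\ell)$, this means
\begin{equation}\label{eq W}
\Big(\frac WD\Big)'=-\frac12-(\ell+c_0)\frac{D'}D+o(1/\ell).
\end{equation}
Define the smooth function $v(\tau)\to\infty$ by $D=2\sin\varphi\;v\,e^{-2v}$. Lemma \ref{lem size} gives $v=\ell+o(1)$. Moreover $-D'/D=(2-1/v)v'$, so $v'\sim1/(4v)$ by \eqref{eq D}. Thus \eqref{eq W} becomes
$$\Big(\frac WD\Big)'=-\frac12+\big(2v+2c_0-1+o(1)\big)v'.$$
Since $W/D\to0$, integration yields $v^2+(2c_0-1+o(1))v=\tau/2$. Therefore
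$$\ell=\sqrt{\tau/2}-\log2+\frac{1+\gamma}2+o(1),$$
which is (b).\hfill$\square$

\medskip
\noindent{\bf Proof of Theorem B.}
After a rotation the common angle of the planes is zero. By White's theorem the rescalings converge smoothly away from the origin, up to the singular time. Since $\theta$ is bounded, Lemma \ref{lem tube}, applied on longer and longer time intervals, gives $\sup_{Q_\rho}|\theta|\to0$.

For small $R_0$ and $t$ close to $T$, the profile curve $z$ meets the circle of radius $R_0$ exactly twice. So its part inside this circle is a single arc. The tangent of the curve $z^m$ has direction $e^{i\theta}$. Hence $z^m$ is a graph over the real axis whose slope tends to zero as $(z,t)\to(0,T)$. Put $q=0$ and $\varepsilon=\min|z|$, which is $o(R)$. For sequences as in Definition \ref{def pinch}, the curves $(z/\rho_j)^m$ converge in $C^1$ to a horizontal line at distance $l^m$ from the origin. By continuity in $t$, the side on which the origin lies and the branch of the $m$-th root are fixed. So $(0,T)$ is a Lawlor neck pinch, modelled on the equivariant neck.

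Let $k$ be the curvature of $z$ and $p=|z^\perp|/r^2$. By \cite[Lemma 3.2]{ss}, with exponent zero, the function $h=|H|/r$ satisfies on the profile curve
$$\partial_th=\Delta h+(m+1)\langle\nabla h,\nabla\log r\rangle+\big(k^2+(2m-1)p^2\big)h.$$
On $r=R_0$ it stays positive up to and including time $T$, by the strong maximum principle. Hence $|H|\ge r/C$ on the arc. So $\theta$ is monotone along the arc and $\delta(\rho)\ge\rho^2/C$.

We now repeat the proof of Lemma \ref{lem angle} with $\alpha=5/2$ and $\rho_j=\sqrt{T-t_j}$. The limits of the normalized angle are radial ancient solutions of the heat equation of growth order less than three. They therefore have the form
$$u_i=\kappa_i+\kappa_i'(|x|^2+2ms).$$
Label the planes so that $\theta$ increases from $E_2$ to $E_1$. Monotonicity gives $\kappa_1'\ge0\ge\kappa_2'$ and $u_1(0,s)\ge u_2(0,s)$. Letting $s\to-\infty$ we get $\kappa_1'=\kappa_2'=0$. Thus the limits are constant, and parts (b) and (c) of the lemma hold with the same proofs. Since $\rho^{-5/2}\delta(\rho)$ is unbounded, $\delta$ decays more slowly than any power of $\rho$. The pinch is therefore nondegenerate.\hfill$\square$

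\end{document}
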